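\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Xan}{X^{an}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}

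\title[Bernoulli Property in Non-archimedean Surface Dynamics]{The Bernoulli Property in Non-archimedean Surface Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hyperbolic automorphism of a projective surface over a non-archimedean field preserves a natural measure on the Berkovich space, constructed by Filip for K3 surfaces.
We prove, in every characteristic, that this measure is Bernoulli and exponentially mixing of all orders.
In particular, it is either a Dirac mass or has positive entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a family of algebraic dynamical systems degenerates, its leading behavior is recorded by a single map on a Berkovich space.
One would like to know how much of the randomness of the family survives in this limit.
For rational maps of the line, Favre and Rivera-Letelier \cite{FRL} showed that the equilibrium measure is still exponentially mixing, and that it has positive entropy unless it is concentrated at one point.

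This paper treats automorphisms of surfaces.
For a hyperbolic automorphism of a complex projective surface, the measure of maximal entropy is mixing and Bernoulli, by the methods of Bedford--Lyubich--Smillie \cite{BLS} as developed by Cantat \cite{Can} and Dujardin \cite{Duj}.
Exponential mixing is due to Dinh--Sibony \cite{DS}, and its extension to all orders to Bianchi--Dinh \cite{BD}.

The non-archimedean counterpart of this measure was introduced by Filip \cite{Fil}.
For a hyperbolic automorphism $f$ of a K3 surface in residue characteristic zero, he constructed closed positive currents with $f^*\eta_\pm=\lambda^{\pm1}\eta_\pm$ and $\eta_\pm\wedge\eta_\pm=0$, and proved that $\eta_+\wedge\eta_-$ is a non-zero invariant measure.
Irokawa \cite{Iro} then showed that over $\mathbb C((t))$ it is the limit, in the hybrid space, of the complex measures of maximal entropy.
Favre--Truong--Xie \cite{FTX} bounded the topological entropy by $\log\lambda$.
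To our knowledge, even the ergodicity of Filip's measure was not known.

\subsection{Context and results}

Let $K$ be a complete non-archimedean field, with no condition on its characteristic or residue characteristic.
Let $X\subset\bP^N_K$ be a smooth, geometrically connected projective surface, and let $\omega$ be the curvature of the standard metric on $H:=\mathcal O_X(1)$.
An automorphism $f$ of $X$ is \emph{hyperbolic} if the spectral radius $\lambda$ of $f^*$ on the real N\'eron--Severi space $N^1(X)$ is larger than $1$.
Filip's construction extends to this setting (\S\ref{ssec:currents}, \S\ref{ssec:basefield}) and gives an invariant probability measure on the Berkovich space $\Xan$:
\[
\mu=\eta_+\wedge\eta_-=\mathrm{const}\cdot\lim_{n\to\infty}\lambda^{-2n}\,(f^n)^*\omega\wedge(f^{-n})^*\omega .
\]

\paragraph{\textbf{Main results}}
Observables are taken in a normed algebra $\cT$ of test functions (Definition~\ref{def:test}).
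It contains all smooth functions of finitely many model functions, so it is dense in $C^0(\Xan)$.

\begin{theorem*}
Let $f$ be a hyperbolic automorphism of a smooth, geometrically connected projective surface $X$ over a complete non-archimedean field.
\begin{enumerate}
\item The support of $\mu$ is metrizable, and $(\Xan,f,\mu)$ is measurably isomorphic to a Bernoulli shift, possibly the shift on one symbol.
\item Either $\mu$ is the Dirac mass at a fixed point, or $\mu$ has no atoms and $0<h_\mu(f)\le\log\lambda$.
In particular, if $f$ has zero topological entropy on $\Xan$, then $\mu$ is a Dirac mass.
\item For $\varphi_0,\dots,\varphi_r\in\cT$ and integers $n_0\le\dots\le n_r$ with $n:=\min_i(n_{i+1}-n_i)$,
\[
\Big|\int\prod_{i=0}^r\varphi_i\circ f^{n_i}\,d\mu-\prod_{i=0}^r\int\varphi_i\,d\mu\Big|\le C_r\,(n+1)\lambda^{-n/2}\prod_{i=0}^r\|\varphi_i\|_\cT .
\]
Every $\varphi\in\cT$ satisfies the central limit theorem, possibly with variance zero.
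\item There are $C,\alpha>0$ such that $\int e^{-\alpha u}\,d\mu\le C$ for every continuous $\omega$-psh function $u$ with $\sup u=0$.
\end{enumerate}
\end{theorem*}

Both cases in (ii) occur for K3 surfaces; see \S\ref{sec:examples}.

\paragraph{\textbf{Context and motivations}}
The complex proofs use Hodge theory, compactness for currents, and Pesin theory, and the measure $\mu$ need not live on classical points where such tools have analogues.
We replace them by a single inequality.
Let $V_\pm(\varphi)$ be the total variation of $dd^c\varphi\wedge\eta_\pm$.
Theorem~\ref{thm:product} says that for test functions $0\le\varphi,\psi\le1$ and all $t>0$,
\begin{equation}\label{eqn:intro}
\int\varphi\psi\,d\mu\le\Big(\int\varphi\,d\mu+tV_+(\varphi)\Big)\Big(\int\psi\,d\mu+tV_-(\psi)\Big)+Ce^{-\alpha t}.
\end{equation}
Forward iteration contracts $V_+$ and backward iteration contracts $V_-$, which gives mixing.
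Because the right side is a product, the inequality can be summed over exponentially many cylinder sets, and this gives the Bernoulli property.

One can view \eqref{eqn:intro} as a reverse Khovanskii--Teissier inequality \cite{LX} for the non-closed currents $\varphi\eta_+$ and $\psi\eta_-$.
The idea of deriving such inequalities from an auxiliary Monge--Amp\`ere equation comes from K\"ahler geometry; see Xiao \cite{Xiao} and Popovici \cite{Pop}.
The non-archimedean equation was solved by Boucksom--Favre--Jonsson \cite{BFJ} under assumptions on the field.
Over any field, Boucksom--Jonsson \cite{BJ} give approximate solutions in the energy topology, building on \cite{BE,BGM}.
We need approximation in total variation, and obtain it from a finite-dimensional version of the variational method of \cite{BBGZ,BFJ}.
Part (iv) is the analogue of a theorem of Dinh--Nguy\^en--Sibony \cite{DNS}.
The use of convex functions of observables, and of a one-sided bound to estimate correlations, follows \cite{Dinh,DS}.

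\subsection{Paper Outline}

In \S\ref{sec:general} we set up currents and test functions, construct $\mu$, and reduce to a convenient base field.
Part (iv) is proved in \S\ref{sec:tails}.
The Monge--Amp\`ere equation is treated in \S\ref{sec:MA}, which involves no dynamics.
These two ingredients are combined in \S\ref{sec:mixing} to prove \eqref{eqn:intro} and part (iii).
Parts (i) and (ii) are proved in \S\ref{sec:bernoulli}, and \S\ref{sec:examples} contains examples and consequences for tropical K3 surfaces.

\subsection{Some further questions and remarks}

The following are not settled here.
\begin{enumerate}
\item Is there a geometric description of the Dirac case?
For polarized endomorphisms, \cite[Conjecture 1]{FTX} predicts that zero entropy forces good reduction.
\item What is the value of $h_\mu(f)$, and how does it compare with the topological entropy?
It can be strictly between $0$ and $\log\lambda$, by \S\ref{ssec:kummer}.
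\item Can the factor $n+1$ be removed from part (iii)?
\end{enumerate}

\paragraph{\textbf{Some conventions}}
The letter $C$ denotes constants that may change from line to line.
Unless stated otherwise, they depend only on $f$ and the embedding of $X$.
Our signs are those of complex analysis, so maxima of psh functions are psh.

\section{General Constructions}\label{sec:general}

We recall the pluripotential theory that will be needed, following \cite[\S1]{BJ} and \cite{BE}, and then construct the invariant measure.
Except in \S\ref{ssec:basefield} and \S\ref{sec:examples}, we assume that $K$ is algebraically closed and spherically complete, with $|K^\times|=\bR_{>0}$.
Every finite-dimensional normed $K$-space then has an orthonormal basis.
Write $K^\circ$ for the valuation ring and $\tilde K$ for the residue field.

\subsection{Forms and currents}

\subsubsection{Models}
A model is a flat projective $K^\circ$-scheme with generic fiber $X$.
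Its normalization in $X$ is finite over it and has reduced special fiber \cite[Theorem 4.20]{BE}.
When the special fiber is reduced, the generic point of each component $E$ is the reduction of a unique point $x_E\in\Xan$, called \emph{divisorial}.
This point lies over the generic point of $X$, and the residue field of $\mathcal H(x_E)$ is $\tilde K(E)$.
It follows that, for any model, only finitely many points of $\Xan$ reduce to generic points of the special fiber.

\subsubsection{Model forms}\label{sssec:forms}
Let $\cD\subset C^0(\Xan)$ be the real span of the model functions; it is dense.
Let $\cZ$ be the space of \emph{model forms}, that is, real numerical classes on models modulo pullback.
Each $\theta\in\cZ$ has a class $[\theta]\in N^1(X)$ and is a difference of nef forms.
If a model metric $\|\cdot\|$ has curvature $\theta$, then $\|\cdot\|e^{-u}$ has curvature $\theta+dd^cu$.
On a model with reduced special fiber where $\theta$ and $\theta'$ are defined, set
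\[
\theta\wedge\theta':=\sum_E(\theta\cdot\theta'\cdot E)\,\delta_{x_E}.
\]
This measure has total mass $[\theta]\cdot[\theta']$.
We use the following known facts.
\begin{itemize}
\item[(a)] The form $\int u\,dd^cv\wedge\theta$ is symmetric in $u,v\in\cD$.
If $u$ vanishes on an open set, then $dd^cu\wedge\theta$ has no mass there \cite{CLD}, \cite[\S8.1]{BE}.
\item[(b)] The map $\cZ\to N^1(X)$ is onto with kernel $dd^c\cD$ \cite[Theorem 4.2.7]{Jell}, and every ample class contains a nef form \cite[\S1]{BJ}.
\item[(c)] If $u\in\cD$ and $\omega+dd^cu$ is nef, then $\sup u\le C+(H^2)^{-1}\int u\,\omega\wedge\omega$.
This is the submean value property of \cite[\S1]{BJ}.
\item[(d)] Call a model metric semipositive if its curvature is nef.
If $\|\cdot\|e^{-u_1}$ and $\|\cdot\|e^{-u_2}$ are semipositive model metrics, then so is $\|\cdot\|e^{-\max(u_1,u_2)}$ \cite{GM}.
On an ample bundle $L$, the functions $u$ giving semipositive model metrics are uniform limits of \emph{Fubini--Study functions} $\frac1m\log\max_j\|s_j\|$, where the $s_j\in H^0(X,mL)$ have no common zero \cite[Theorem 7.8]{BE}.
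\end{itemize}

\subsubsection{Currents with continuous potentials}
Applying (c) to all real multiples of $u$ shows that $dd^cu=0$ only for constant $u$.
Fix a linear section $\sigma\colon N^1(X)\to\cZ$ with $\sigma(H)=\omega$.
By (b), $\cZ$ is a dense subspace of the Banach space
\[
\cC:=N^1(X)\oplus C^0(\Xan)/\bR .
\]
We call its elements \emph{currents}, write them as $R=\sigma(a)+dd^cg$, and set $[R]:=a$ and $\|R\|:=|a|+\sup g-\inf g$.
A current is \emph{positive} if it is a limit of nef model forms.
A continuous function $u$ is \emph{$S$-psh} if $S+dd^cu\ge0$.

Apply (b) to the ample classes $CH\pm a_i$, where the $a_i$ form a basis of $N^1(X)$.
This gives, for every current $R$, a continuous function $h$ with
\begin{equation}\label{eqn:dominate}
C\|R\|\,\omega-R+dd^ch\ge0,\qquad\sup|h|\le C\|R\| .
\end{equation}
By approximation, (d) shows that continuous $\omega$-psh functions are uniform limits of Fubini--Study functions.
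It also shows that the maximum of two $S$-psh functions is $S$-psh, for any current $S$: adding a small nef form makes $[S]$ rational and ample.

As usual, integration by parts extends the wedge product by continuity to positive currents $S,T$.
The result is a positive Radon measure $S\wedge T$ of mass $[S]\cdot[T]$, depending weakly continuously on $(S,T)$.
We extend it bilinearly to differences of positive currents.

\subsection{Test functions}

\begin{definition}[Domination]\label{def:test}
A positive current $\beta$ \emph{dominates} $\varphi\in C^0(\Xan)$ if $\beta\pm dd^c\varphi\ge0$.
Functions dominated by some $\beta$ are \emph{test functions}.
They form a space $\cT\supset\cD$, with norm
\[
\|\varphi\|_\cT:=\sup|\varphi|+\inf\{H\cdot[\beta]:\beta\text{ dominates }\varphi\}.
\]
\end{definition}

The symmetry in (a) persists, by approximation, for two test functions and a positive current.
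If $\beta$ dominates $\varphi$ and $T\ge0$, then $|dd^c\varphi\wedge T|\le\beta\wedge T$ as measures.
Hence, for $R$ a difference of positive currents,
\begin{equation}\label{eqn:CLN}
\Big|\int\varphi\,R\wedge T\Big|\le C\,\|\varphi\|_\cT\,\|R\|\,(H\cdot[T]).
\end{equation}
To see this, write $R=\sigma(a)+dd^cg$.
The first summand is a combination of fixed nef forms with coefficients $O(|a|)$, and for the second we integrate by parts.

\begin{lemma}[Chain rule]\label{lem:chain}
Let $h_1,\dots,h_k\colon\Xan\to[0,1]$ be dominated by $\beta_1,\dots,\beta_k$.
There is a positive current $\beta$ of class $(k+1)\sum[\beta_i]$ that dominates $G(h_1,\dots,h_k)$ simultaneously for all $G\in C^2([0,1]^k)$ whose first and second partial derivatives are bounded by $1$ in absolute value.
\end{lemma}

\begin{proof}
Put $h=(h_1,\dots,h_k)$, $S=(k+1)\sum\beta_i$, and $Q(y)=\frac k2\sum y_i^2$.
The functions $Q\pm G$ are convex, with partial derivatives bounded by $k+1$.
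So they are uniform limits of finite maxima of affine functions whose slopes satisfy the same bound.
The composition of such an affine function with $h$ is $S$-psh, hence so is $(Q\pm G)(h)$.
Take $\beta=S+dd^cQ(h)$, which is positive by the case $G=0$.
\end{proof}

In particular $\cT$ is an algebra and $\|\varphi\psi\|_\cT\le C\|\varphi\|_\cT\|\psi\|_\cT$.

\subsection{The invariant currents}\label{ssec:currents}

By the Hodge index theorem, $f^*$ has isotropic nef eigenvectors $e_\pm\in N^1(X)$ with eigenvalues $\lambda^{\pm1}$.
They satisfy $e_+\cdot e_->0$, and their orthogonal complement is negative definite.
Scale them so that $(f^{\pm n})^*H=\lambda^ne_\pm+O(1)$ for $n\ge0$.
With $c:=(e_+\cdot e_-)^{-1/2}$, define
\[
\eta_{\pm,n}:=c\lambda^{-n}(f^{\pm n})^*\omega,\qquad\mu_n:=\eta_{+,n}\wedge\eta_{-,n}.
\]
The next statement is the construction of \cite{Can,Fil}, with a rate.

\begin{proposition}[Convergence to the currents]\label{prop:currents}
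There are positive currents $\eta_\pm$ of class $ce_\pm$ with $\|\eta_{\pm,n}-\eta_\pm\|\le C(n+1)\lambda^{-n}$.
Up to scale, they are the only currents with $f^*\eta_\pm=\lambda^{\pm1}\eta_\pm$.
They satisfy $\eta_\pm\wedge\eta_\pm=0$, and $\mu:=\eta_+\wedge\eta_-$ is an invariant probability measure.
\end{proposition}

\begin{proof}
Write $f^*\sigma(a)=\sigma(f^*a)+dd^c\gamma(a)$ with $\gamma\colon N^1(X)\to\cD$ linear.
By induction,
\[
(f^n)^*\omega=\sigma\big((f^n)^*H\big)+\sum_{i=0}^{n-1}dd^c\Big(\gamma\big((f^{n-1-i})^*H\big)\circ f^i\Big).
\]
So $\lambda^{-n}(f^n)^*\omega$ is within $C(n+1)\lambda^{-n}$ of $\sigma(e_+)+dd^c\sum_{i\ge0}\lambda^{-1-i}\gamma(e_+)\circ f^i$.
The same argument applies to $f^{-1}$.
The limits are positive and are scaled by $f^*$ as stated, so $\mu$ is invariant.
Uniqueness holds because the eigenvalues $\lambda^{\pm1}$ are simple on $N^1(X)$ and $f^*$ is an isometry of $C^0(\Xan)/\bR$.
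Finally, the positive measures $\eta_\pm\wedge\eta_\pm$ and $\mu$ have masses $0$ and $1$.
\end{proof}

Together with \eqref{eqn:CLN}, this gives
\begin{equation}\label{eqn:rate}
\Big|\int\varphi\,d\mu-\int\varphi\,d\mu_n\Big|\le C(n+1)\lambda^{-n}\|\varphi\|_\cT .
\end{equation}

\subsubsection{Variation along the currents}
For $\varphi\in\cT$, let $V_\pm(\varphi)$ be the total variation of the measure $dd^c\varphi\wedge\eta_\pm$.
If $\beta$ dominates $\varphi$, then $V_\pm(\varphi)\le[\beta]\cdot[\eta_\pm]$.
Moreover $(f^n)^*\beta$ dominates $\varphi\circ f^n$, and
\begin{equation}\label{eqn:contract}
[(f^n)^*\beta]\cdot[\eta_\pm]=\lambda^{\mp n}[\beta]\cdot[\eta_\pm]\qquad(n\in\bZ).
\end{equation}

\subsection{Changing the base field}\label{ssec:basefield}

An arbitrary complete non-archimedean field $K$ has an extension $K'$ of the kind assumed above.
The number $\lambda$ does not change, since it is the growth rate of $(f^n)^*H\cdot H$.
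The measures $\mu_n$ are defined over $K$, and they are the images of those over $K'$ under the equivariant surjection $X_{K'}^{an}\to\Xan$ \cite[\S8.1]{BE}.
They therefore converge to the image of the measure over $K'$, and we call this limit $\mu$.
For K3 surfaces it is Filip's measure, normalized to have mass one, since his currents are the same limits up to scale.

A test function on $\Xan$ is by definition one whose pullback is a test function, with the norm of the pullback.
Parts (iii) and (iv) of the main theorem then descend from $K'$ to $K$.
So does part (i): a Hausdorff continuous image of a compact metrizable space is metrizable, and a factor of a Bernoulli shift is Bernoulli \cite{Orn}.
Part (ii) will be deduced from part (i) over any field.

\section{Exponential tails of psh functions}\label{sec:tails}

We show that a psh function is very negative only on a set of exponentially small measure.
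The reason is that $\mu$ is exponentially close to $\mu_n$, while the atoms of $\mu_n$ have radius at least $e^{-Cn}$ in a sense made precise below.

\subsection{The atoms of the approximating measures}

\subsubsection{A finite projection}
Let $\cX_0$ be the closure of $X$ in $\bP^N_{K^\circ}$.
After a change of coordinates in $\mathrm{GL}_{N+1}(K^\circ)$, the coordinates $z_0,z_1,z_2$ have no common zero on $\cX_0$.
They define a finite morphism $\pi\colon\cX_0\to\bP^2_{K^\circ}$, which on $X$ is flat of degree $D:=H^2$.
The standard metric on $H$ is the pullback of the standard metric on $\bP^2$.
Fix $e\ge1$ such that each $z_i/z_a$, with $a\in\{0,1,2\}$, satisfies a monic equation of degree $e$ over $K^\circ[z_0/z_a,z_1/z_a,z_2/z_a]$.

\subsubsection{A Lipschitz bound}
For points $p,q$ of $X$ with values in a complete extension of $K$, let
\[
d(p,q):=\frac{\max_{i,j}|p_iq_j-p_jq_i|}{\max_i|p_i|\,\max_j|q_j|}.
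\]
The points have the same reduction in $\bP^N$ exactly when $d(p,q)<1$.
The minors $p_iq_j-p_jq_i$ generate the ideal of the diagonal in $X\times X$, and their pullbacks by $f^{\pm1}\times f^{\pm1}$ lie in this ideal.
Since $(X\times X)^{an}$ is compact, there is $\Lambda\ge1$, independent of the extension, with $d(f^{\pm1}p,f^{\pm1}q)\le\Lambda\,d(p,q)$.

\begin{lemma}[Values at the atoms]\label{lem:atoms}
There is $C_1>0$ such that $u(x)\ge\sup u-C_1(n+1)$ for every $n\ge0$, every atom $x$ of $\mu_n$, and every continuous $\omega$-psh function $u$.
\end{lemma}

\begin{proof}
By Fubini--Study approximation, it suffices to show that $\|s(x)\|\ge e^{-C_1(n+1)m}$ for $s\in H^0(X,mH)$ with $\sup\|s\|=1$.

Choose a complete algebraically closed extension $K'$ and a point $p\in X(K')$ above $x$.
We may assume $|z_0(p)|=\max_i|z_i(p)|$, and we use the coordinates $w_i=z_i/z_0$.
Put $\rho:=(2\Lambda^n)^{-e}$.
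Let $\bD\subset\mathbb A^{2,an}_{K'}$ be the closed bidisc of radius $\rho$ centered at $\pi(p)$, and let $U$ be the connected component of $\pi^{-1}(\bD)$ containing $p$.
The map $U\to\bD$ is finite and flat, hence surjective.

\emph{Step 1: all of $U$ lies above $x$.}
Let $P_i(T;w_1,w_2)$ be the monic equation of $w_i$.
On $U$ we have $|w_i|\le1$, and $P_i$ has coefficients in $K^\circ$, so
\[
\big|P_i\big(w_i;w_1(p),w_2(p)\big)\big|\le\rho\quad\text{on }U.
\]
Thus $w_i$ maps $U$ into the union of the closed discs of radius $\rho^{1/e}$ around the roots of $P_i(T;w_1(p),w_2(p))$.
Two such discs are equal or disjoint, and $U$ is connected, so $|w_i-w_i(p)|\le\rho^{1/e}$ on $U$.
For every point $q$ of $U$ with values in an extension of $K'$, we get $d(f^{\pm n}q,f^{\pm n}p)\le\Lambda^n\rho^{1/e}=\frac12$.

Let $\cX_n$ be the closure of the image of $(f^n,f^{-n})\colon X\to\bP^N_{K^\circ}\times\bP^N_{K^\circ}$.
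We have shown that every point in the image of $U$ in $\Xan$ has the same reduction on $\cX_n$ as $x$.
Both forms $\eta_{\pm,n}$ are defined on $\cX_n$, so the reduction of the atom $x$ is a generic point of the special fiber.
The image of $U$ is therefore finite.
Being connected, it equals $\{x\}$.

\emph{Step 2: comparison with a polynomial.}
Let $F\in H^0(\bP^2,\mathcal O(mD))$ be the norm of $s$ along $\pi$.
Then $\|F(y)\|$ is the product of the values $\|s(q)\|$ over the $D$ points $q$ of the fiber above $y$, counted with multiplicity.
If $y\in\bD$, one of these points lies in $U$, so Step 1 gives $\|F(y)\|\le\|s(x)\|$.
Let $\zeta$ be the Gauss point of $\bP^2$.
Expanding $F$ around the center of $\bD$ gives
\[
\|s(x)\|\ge\sup_{\bD}\|F\|\ge\rho^{mD}\|F(\zeta)\| .
\]
Each point $q\in\Xan$ above $\zeta$ reduces to a generic point of the special fiber of $\cX_0$.
Since $\omega$ is ample on $\cX_0$, these finitely many points are atoms of $\omega\wedge\omega$.
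Apply \S\ref{sssec:forms}(c) to $\max(\frac1m\log\|s\|,-t)$ with $t$ large.
This gives $\|s(q)\|\ge e^{-Cm}$ at each of them, hence $\|F(\zeta)\|\ge e^{-Cm}$.
The lemma follows from the choice of $\rho$.
\end{proof}

\subsection{The tail estimate}

Write $\mu_\infty:=\mu$, and put $\theta_j:=\eta_{+,j}+\eta_{-,j}$ for finite $j$.

\begin{theorem}[Exponential tails]\label{thm:tails}
There are $C,\alpha>0$ such that
\[
\mu_j(\{u\le-t\})\le Ce^{-\alpha t}
\]
for all $t\ge0$, all $0\le j\le\infty$, and all continuous $\omega$-psh $u$ with $\sup u=0$.
For finite $j$, the same holds for continuous $\theta_j$-psh $u$ with $\sup u=0$.
\end{theorem}

\begin{proof}
The masses of the $\mu_j$ are bounded, so we may assume $t\ge C_1+1$.
Let $n$ be the largest integer with $C_1(n+1)\le t-1$, and set
\[
\chi:=\max(u,1-t)-\max(u,-t).
\]
Then $0\le\chi\le1$, and $\chi=1$ on $\{u\le-t\}$.
By Lemma~\ref{lem:atoms}, $\chi$ vanishes on the support of $\mu_j$ for every $j\le n$, which settles these $j$.
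Since $\chi$ is a difference of $\omega$-psh functions, it is dominated by a current of class $2H$, so $\|\chi\|_\cT\le C$.
For $j>n$, \eqref{eqn:rate} now gives
\[
\int\chi\,d\mu_j=\int\chi\,d\mu_j-\int\chi\,d\mu_n\le C(n+1)\lambda^{-n}\le Ce^{-\alpha t}.
\]

The currents $\theta_j$ are bounded in $\cC$.
By \eqref{eqn:dominate}, there are uniformly bounded functions $h_j$ such that $(u+h_j)/C$ is $\omega$-psh whenever $u$ is $\theta_j$-psh.
The second statement follows, after changing $C$ and $\alpha$.
\end{proof}

Integrating in $t$ gives part (iv) of the main theorem, with exponent $\alpha/2$.

\section{Approximate solutions of the Monge--Amp\`ere equation}\label{sec:MA}

Given a measure on finitely many divisorial points, we construct a semipositive model metric whose Monge--Amp\`ere measure almost dominates it.
We begin with two inequalities that will be applied on the components of special fibers.

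\subsection{Two inequalities on surfaces}

Here all surfaces are integral and projective over $\tilde K$.

\begin{lemma}[Reverse Khovanskii--Teissier inequality]\label{lem:KT}
Nef classes $A,B,M$ on a surface satisfy $2(M\cdot A)(M\cdot B)\ge(M^2)(A\cdot B)$.
\end{lemma}

\begin{proof}
We may assume that the surface is smooth and $M^2>0$.
Write $A=aM+A'$ and $B=bM+B'$ with $A',B'$ orthogonal to $M$.
Then $a,b\ge0$, $-A'^2\le a^2M^2$, and $-B'^2\le b^2M^2$.
The intersection form is negative definite on $M^\perp$, so $A'\cdot B'\le abM^2$.
Hence $A\cdot B\le2abM^2$.
\end{proof}

\begin{lemma}[Counting sections]\label{lem:count}
Let $p\colon E'\to E$ be a birational morphism of surfaces, $A$ a very ample line bundle on $E$, and $M$ a nef line bundle on $E'$.
Then
\[
h^0(E',M)\le\tfrac12M^2+2\,M\cdot p^*A+1 .
\]
\end{lemma}

\begin{proof}
Passing to a resolution, assume that $E'$ is smooth.
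By Bertini's theorem, the pullback $Y$ of a general member of $|A|$ is an integral curve.
It is nef and $Y^2\ge1$.
Fix a smooth point $y\in Y$ and put $\delta:=M\cdot Y$.
To a non-zero section of $M$ attach the pair $(a,b)$, where $a$ is its order along $Y$ and $b$ is the order at $y$ of the induced section of $(M-aY)|_Y$.
The set $S$ of these pairs has $h^0(M)$ elements \cite[\S1]{LM}.
From $0\le b\le(M-aY)\cdot Y$ we get $S\subset[0,\delta]^2$.

If $S$ lies on a line, it has at most $\delta+1$ elements.
Otherwise the $k$-fold sums of $S$ show that $h^0(kM)$ grows quadratically, so $M$ is big.
The convex hull of $S$ lies in the Okounkov body of $M$, which has area $\frac12M^2$ \cite[Theorem 2.3]{LM}.
Its boundary contains at most $4\delta$ lattice points, and Pick's formula gives the bound.
\end{proof}

\subsection{Prescribing the masses}

\begin{theorem}[Approximate solutions]\label{thm:MA}
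Let $L$ be an ample line bundle on $X$, with a model metric $\|\cdot\|$ of curvature $\theta$.
Let $\nu=\sum_{i=1}^k\nu_i\delta_{x_i}$ be a probability measure on divisorial points, with all $\nu_i>0$.
For every $\ve>0$ there is a Fubini--Study function $u$ with
\[
(\theta+dd^cu)\wedge(\theta+dd^cu)\ge(1-\ve)(L^2)\,\nu .
\]
\end{theorem}

\begin{proof}
Fix $m$ such that $mL$ is very ample, and put $W:=H^0(X,mL)$ and $N_m:=\dim W$.
Each $|s|_i:=\|s(x_i)\|$ is a norm on $W$.
For $\tau\in\bR^k$ consider the norm
\[
|s|_\tau:=\max_ie^{-\tau_i}|s|_i .
\]
Let $\Phi(\tau)$ be minus the logarithm of the induced norm of a fixed generator of $\det W$.

\emph{Step 1: choosing the weights.}
The function $\Phi$ is continuous, and adding a constant $b$ to all the $\tau_i$ increases it by $N_mb$.
Since $|\cdot|_\tau\ge e^{-\tau_i}|\cdot|_i$ for each $i$, the function $\Phi(\tau)-N_m\min_i\tau_i$ is bounded above.
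So $\Phi(\tau)-N_m\sum\nu_i\tau_i$ descends to $\bR^k/\bR(1,\dots,1)$ and tends to $-\infty$ at infinity there.
Fix a point $\tau$ where it is maximal.

Let $W^\circ$ be the unit ball of $|\cdot|_\tau$, and let $d_i$ be the dimension of the $\tilde K$-vector space
\[
W_i:=W^\circ/\{s\in W^\circ:|s|_i<e^{\tau_i}\}.
\]
We claim that $d_i\ge N_m\nu_i$.
Choose an orthonormal basis for $|\cdot|_\tau$ in which all but $d_i$ vectors satisfy $|s|_i<e^{\tau_i}$.
Let $\tau'$ be obtained by decreasing $\tau_i$ by a small $\delta>0$.
For $|\cdot|_{\tau'}$, the $d_i$ exceptional vectors have norm at most $e^\delta$, and the others still have norm at most $1$.
Hence $\Phi(\tau')\ge\Phi(\tau)-d_i\delta$.
Maximality gives $\Phi(\tau')\le\Phi(\tau)-N_m\nu_i\delta$, which proves the claim.

\emph{Step 2: the metric.}
Take any orthonormal basis $(s_j)$ for $|\cdot|_\tau$, and set $u:=\frac1m\log\max_j\|s_j\|$.
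Since $d_i>0$, we have $mu(x_i)=\tau_i$.

Fix, independently of $m$, a model $\cX$ with reduced special fiber on which each $x_i$ corresponds to a component $E_i$, together with a very ample line bundle $\cA$ on $\cX$.
Choose a model $\cX'\to\cX$ with reduced special fiber on which $(s_j)$ defines a morphism to $\bP^{N_m-1}_{K^\circ}$.
Let $\cM$ be the pullback of $\mathcal O(1)$.
It is nef and represents $m(\theta+dd^cu)$.

The component $E_i'$ of $\cX'$ corresponding to $x_i$ maps birationally to $E_i$.
Elements of $W^\circ$ extend to sections of $\cM$.
Such a section vanishes on $E_i'$ exactly when $|s|_i<e^{mu(x_i)}=e^{\tau_i}$.
Therefore $h^0(E_i',\cM)\ge d_i\ge N_m\nu_i$.
Both $\cM$ and the pullback of $\cA$ are nef on all components, so $\cM\cdot\cA\cdot E_i'\le m\,L\cdot\cA|_X$.
By Lemma~\ref{lem:count}, the mass of $(\theta+dd^cu)^2$ at $x_i$ is
\[
m^{-2}(\cM^2\cdot E_i')\ge m^{-2}\big(2N_m\nu_i-4m\,L\cdot\cA|_X-2\big).
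\]
The right side tends to $(L^2)\nu_i$ as $m\to\infty$.
The measure is positive elsewhere, so any large $m$ works.
\end{proof}

\section{Decay of correlations}\label{sec:mixing}

We now prove \eqref{eqn:intro} and deduce part (iii) of the main theorem.
The Monge--Amp\`ere equation is solved in a class close to $[\eta_+]+[\eta_-]$.
This class has self-intersection $2$, which cancels the factor $2$ in Lemma~\ref{lem:KT}.

\subsection{The product inequality}

\begin{theorem}[Product inequality]\label{thm:product}
There are $C,\alpha>0$ such that for all $\varphi,\psi\in\cT$ with values in $[0,1]$ and all $t>0$,
\[
\int\varphi\psi\,d\mu\le\Big(\int\varphi\,d\mu+tV_+(\varphi)\Big)\Big(\int\psi\,d\mu+tV_-(\psi)\Big)+Ce^{-\alpha t}.
\]
\end{theorem}

\begin{proof}
Assume that the left side is positive.
It is the limit of $m_j:=\int\varphi\psi\,d\mu_j$, so for large $j$ we can form $\nu_j:=\varphi\psi\,\mu_j/m_j$.
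This is a probability measure on finitely many divisorial points.

The form $\theta_j=\eta_{+,j}+\eta_{-,j}$ is a positive multiple of the curvature of a semipositive model metric on the ample bundle $(f^j)^*H+(f^{-j})^*H$.
Moreover $[\theta_j]^2\to2$.
Theorem~\ref{thm:MA} gives $u_j\in\cD$ and $\ve_j\in[0,1)$, with $\ve_j\to0$, such that $\theta_j+dd^cu_j$ is nef and
\[
\sup u_j=0,\qquad(\theta_j+dd^cu_j)^2\ge2(1-\ve_j)\nu_j .
\]
Set $v_j:=\max(u_j,-t)$ and $\Omega_j:=\theta_j+dd^cv_j$.
By \S\ref{sssec:forms}(d), $\Omega_j$ is a nef model form.
By \S\ref{sssec:forms}(a), we still have $\Omega_j^2\ge2(1-\ve_j)\nu_j$ on the open set $\{u_j>-t\}$.

Let $x$ be an atom of $\nu_j$ in this set.
Choose a model with reduced special fiber on which $\eta_{\pm,j}$ and $\Omega_j$ are defined, and apply Lemma~\ref{lem:KT} on the component corresponding to $x$:
\[
2\,(\eta_{+,j}\wedge\Omega_j)(\{x\})\,(\eta_{-,j}\wedge\Omega_j)(\{x\})\ge\Omega_j^2(\{x\})\,\mu_j(\{x\}).
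\]
Multiplying by $\frac12\varphi(x)\psi(x)$, we obtain
\[
(\varphi\,\eta_{+,j}\wedge\Omega_j)(\{x\})\cdot(\psi\,\eta_{-,j}\wedge\Omega_j)(\{x\})\ge(1-\ve_j)\,m_j\,\nu_j(\{x\})^2 .
\]
Take square roots, sum over $x$, and apply the Cauchy--Schwarz inequality:
\begin{equation}\label{eqn:CS}
\Big(\int\varphi\,\eta_{+,j}\wedge\Omega_j\Big)\Big(\int\psi\,\eta_{-,j}\wedge\Omega_j\Big)\ge(1-\ve_j)\,m_j\,\nu_j(\{u_j>-t\})^2 .
\end{equation}

Since $m_j\nu_j\le\mu_j$, Theorem~\ref{thm:tails} bounds the right side from below:
\[
m_j\,\nu_j(\{u_j>-t\})^2\ge m_j-2m_j\,\nu_j(\{u_j\le-t\})\ge m_j-Ce^{-\alpha t}.
\]
For the left side, the classes $[\Omega_j]=[\theta_j]$ are bounded.
So \eqref{eqn:CLN} and Proposition~\ref{prop:currents} allow us to replace $\eta_{+,j}$ by $\eta_+$, with an error that tends to zero.
Integrating by parts,
\begin{align*}
\int\varphi\,\eta_{+,j}\wedge\Omega_j&=\int\varphi\,\eta_+\wedge\theta_j+\int v_j\,dd^c\varphi\wedge\eta_++o(1)\\
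&\le\int\varphi\,d\mu+tV_+(\varphi)+o(1).
\end{align*}
Here we used $|v_j|\le t$ and the weak convergence $\eta_+\wedge\theta_j\to\eta_+\wedge(\eta_++\eta_-)=\mu$.
The second factor is treated in the same way.
Let $j\to\infty$ in \eqref{eqn:CS}.
\end{proof}

\begin{corollary}[Covariance bound]\label{cor:cov}
If $\varphi,\psi\in\cT$ take values in $[0,1]$ and $V_+(\varphi),V_-(\psi)\le\ve\le\frac12$, then
\[
\Big|\int\varphi\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le C\ve\log\frac1\ve .
\]
\end{corollary}

\begin{proof}
Taking $t=\alpha^{-1}\log\frac1\ve$ gives the upper bound.
For the lower bound, replace $\varphi$ by $1-\varphi$.
\end{proof}

\subsection{Mixing of all orders}

\begin{proof}[Proof of part (iii) of the main theorem]
By multilinearity we may assume $0\le\varphi_i\le1$ and $\|\varphi_i\|_\cT\le2$.
By invariance we may assume $n_0=0$.
Put $k:=\lfloor n_1/2\rfloor$ and
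\[
\varphi:=\prod_{i=1}^r\varphi_i\circ f^{n_i-k},\qquad\psi:=\varphi_0\circ f^{-k}.
\]
Lemma~\ref{lem:chain} and \eqref{eqn:contract} give $V_+(\varphi)\le C_r\lambda^{-n/2}$ and $V_-(\psi)\le C\lambda^{-n/2}$.
For large $n$, Corollary~\ref{cor:cov} splits off the factor $\int\varphi_0\,d\mu$ with error at most $C_r(n+1)\lambda^{-n/2}$.
For bounded $n$ this estimate is trivial.
Induction on $r$ proves the inequality.

The norm on $\cT$ bounds the supremum norm and is submultiplicative up to a constant.
It also satisfies $\|\varphi\circ f^n\|_\cT\le C\lambda^{|n|}\|\varphi\|_\cT$.
With exponential mixing of all orders, these are the hypotheses of Bj\"orklund--Gorodnik \cite[Theorem 1.1]{BG}.
Their theorem states that for $\varphi\in\cT$ of mean zero, $n^{-1/2}\sum_{i<n}\varphi\circ f^i$ converges in law to a centered Gaussian of variance $\sum_{i\in\bZ}\int\varphi\cdot\varphi\circ f^i\,d\mu$.
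\end{proof}

\section{The Bernoulli property}\label{sec:bernoulli}

We code the dynamics by finite partitions with thin boundaries.
The product inequality shows that two blocks of length $\ell$ are almost independent once they are separated by a gap of order $\log\ell$.
An entropy computation then passes from finite blocks to the entire past.

\subsection{Independence of distant blocks}

\subsubsection{Good codings}
For $h\in\cD$, call $\tau\in\bR$ a \emph{good threshold} if
\[
\sum_{k\ge0}\lambda^{k/4}\,\mu\big(\{|h-\tau|\le\lambda^{-k/2}\}\big)<\infty .
\]
The integral of this sum over $\tau\in\bR$ is $2\sum\lambda^{-k/4}$, so almost every $\tau$ is good.
A \emph{good coding} is a map
\[
\xi=(\mathbf 1_{\{h_l>\tau_l\}})_{l=1}^r\colon\Xan\to\{0,1\}^r
\]
in which each $\tau_l$ is a good threshold for $h_l\in\cD$.
Put $\xi_k:=\xi\circ f^k$, and $\xi_J:=(\xi_k)_{k\in J}$ for an interval of integers $J$.
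In this section constants may depend on $\xi$.

\begin{proposition}[Almost independence]\label{prop:blocks}
Let $\xi$ be a good coding and $n,\ell\ge1$.
For $J_+=[n,n+\ell)$ and $J_-=(-n-\ell,-n]$,
\[
\sum_{a,b}\big|\mu(\xi_{J_+}=a,\ \xi_{J_-}=b)-\mu(\xi_{J_+}=a)\,\mu(\xi_{J_-}=b)\big|\le C\ell^2\lambda^{-n/4}.
\]
\end{proposition}

\begin{proof}
For $k\in\bZ$ and $1\le l\le r$, define
\[
\chi_{l,k}:=1+\lambda^{|k|/2}\big(\max(h_l,\tau_l)-\max(h_l,\tau_l+\lambda^{-|k|/2})\big).
\]
This function takes values in $[0,1]$, and it equals $\mathbf 1_{\{h_l>\tau_l\}}$ outside a set of measure at most $C\lambda^{-|k|/4}$.
If $S$ dominates $h_l$, both maxima are $S$-psh.
Hence $\chi_{l,k}$ is dominated by a positive current of class $2\lambda^{|k|/2}[S]$.

For a word $a=(a_{l,k})$ indexed by $l\le r$ and $k\in J_+$, let $\varphi_a$ be the product over $(l,k)$ of $\chi_{l,k}\circ f^k$ when $a_{l,k}=1$, and of $1-\chi_{l,k}\circ f^k$ when $a_{l,k}=0$.
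Define $\psi_b$ in the same way using $J_-$.
Both families are partitions of unity.
Outside a single set of measure at most $C\lambda^{-n/4}$, they coincide with the indicator functions of the sets $\{\xi_{J_+}=a\}$ and $\{\xi_{J_-}=b\}$.
It therefore suffices to bound $\sum_{a,b}|\Delta_{ab}|$, where
\[
\Delta_{ab}:=\int\varphi_a\psi_b\,d\mu-\int\varphi_a\,d\mu\int\psi_b\,d\mu .
\]

For any choice of signs, $\sum_a\pm\varphi_a$ has the form $G((\chi_{l,k}\circ f^k)_{l,k})$.
Here $G$ is affine in each of its $r\ell$ variables and $|G|\le1$ on the unit cube, so its first and second partial derivatives are bounded by $4$.
By Lemma~\ref{lem:chain} and \eqref{eqn:contract}, one current $\beta$ dominates all of these sums, with
\[
[\beta]\cdot[\eta_+]\le C\ell\sum_{k\ge n}\lambda^{k/2}\lambda^{-k}\le C\ell\lambda^{-n/2}.
\]
Thus $\sum_a\pm\,dd^c\varphi_a\wedge\eta_+\le\beta\wedge\eta_+$ for every choice of signs.
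Taking densities with respect to a common measure, and choosing the signs pointwise, we get $\sum_a|dd^c\varphi_a\wedge\eta_+|\le\beta\wedge\eta_+$.
The same reasoning applies to the $\psi_b$, so
\[
\sum_aV_+(\varphi_a)\le\delta,\qquad\sum_bV_-(\psi_b)\le\delta,\qquad\delta:=C\ell\lambda^{-n/2}.
\]

Apply Theorem~\ref{thm:product} to each of the $4^{r\ell}$ pairs $(\varphi_a,\psi_b)$, with $t=\alpha^{-1}(r\ell\log4+n\log\lambda)$.
Summing gives
\[
\sum_{a,b}\max(\Delta_{ab},0)\le(1+t\delta)^2-1+C\lambda^{-n}.
\]
Since $\sum\Delta_{ab}=0$, the left side equals $\frac12\sum|\Delta_{ab}|$, and it is at most $1$.
It is therefore at most $3t\delta+C\lambda^{-n}$, whether or not $t\delta\le1$.
Finally, $t\delta\le C\ell(\ell+n)\lambda^{-n/2}\le C\ell^2\lambda^{-n/4}$.
\end{proof}

\subsection{From blocks to the entire past}

\subsubsection{Ornstein's theory}
The $\bar d$-distance between two laws on words of length $m$ is the least expected proportion of disagreeing letters over all couplings.
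A stationary finite-valued process $(\xi_k)$ is \emph{very weak Bernoulli} if for every $\ve>0$ there is $m$ with the following property: the expected $\bar d$-distance between the law of $\xi_{[0,m)}$ and its conditional law given $\xi_{(-\infty,0)}$ is less than $\ve$.
Such a process is isomorphic to a Bernoulli shift.
An automorphism of a standard probability space whose $\sigma$-algebra is generated by an increasing sequence of Bernoulli factors is itself Bernoulli.
For these results see \cite{Orn}, and also \cite[Chapter IV]{Shi}.

\begin{proposition}[Good codings are very weak Bernoulli]\label{prop:VWB}
For every good coding $\xi$, the process $(\xi_k)$ is very weak Bernoulli.
\end{proposition}

\begin{proof}
Write $\mathsf H$ for Shannon entropy and $\mathsf I$ for mutual information.
Put $\mathsf H_\ell:=\mathsf H(\xi_{[0,\ell)})$ and $\mathsf h:=\lim\mathsf H_\ell/\ell$.

Let $\ell\ge2$.
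By Proposition~\ref{prop:blocks} and stationarity, there is a gap $g=g(\ell)\le C\log\ell$ such that the joint law of $\xi_{[-\ell,0)}$ and $\xi_{[g,g+\ell)}$ is within $\ell^{-2}$, in $L^1$, of the product of the marginals.
If two laws on $M\ge2$ points are within $\ve\le\frac12$ in $L^1$, their entropies differ by at most $\ve\log(M/\ve)$ \cite[Theorem 17.3.3]{CT}.
Here $M=4^{r\ell}$, so
\begin{equation}\label{eqn:info}
\mathsf I\big(\xi_{[g,g+\ell)};\xi_{[-\ell,0)}\big)\le C/\ell .
\end{equation}
It follows that
\[
\mathsf H_{2\ell}+gr\log2\ge\mathsf H_{2\ell+g}\ge2\mathsf H_\ell-C/\ell,
\]
and hence $\mathsf H_\ell/\ell-\mathsf H_{2\ell}/(2\ell)\le C\ell^{-1}\log\ell$.
Sum this over $\ell,2\ell,4\ell,\dots$.
Since conditioning on a longer past decreases entropy, we obtain
\begin{equation}\label{eqn:entropyrate}
\mathsf H\big(\xi_0\mid\xi_{[-\ell,0)}\big)\le\mathsf H_\ell/\ell\le\mathsf h+C\ell^{-1}\log\ell .
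\end{equation}

Now take $\ell$ large and $m:=\lfloor\sqrt\ell\rfloor$, so that $g<m$.
We have $\mathsf H(\xi_{[0,m)}\mid\xi_{(-\infty,0)})=m\mathsf h$, so \eqref{eqn:entropyrate} gives
\[
\mathsf I\big(\xi_{[0,m)};\xi_{(-\infty,0)}\mid\xi_{[-\ell,0)}\big)=\mathsf H\big(\xi_{[0,m)}\mid\xi_{[-\ell,0)}\big)-m\mathsf h\le C\ell^{-1/2}\log\ell .
\]
Combining this with \eqref{eqn:info} by the chain rule for mutual information,
\[
\mathsf I\big(\xi_{[g,m)};\xi_{(-\infty,0)}\big)\le C\ell^{-1/2}\log\ell\longrightarrow0 .
\]
By Pinsker's inequality, the expected total variation distance between the law of $\xi_{[g,m)}$ and its conditional law given the past tends to zero.
The remaining $g$ letters contribute at most $g/m\to0$ to the $\bar d$-distance.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of parts (i) and (ii) of the main theorem]
Let $K_0\subset K$ be the closure of a countable, algebraically closed, non-trivially valued subfield over which $X\subset\bP^N$ and $f$ are defined.
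The compact space $X_{K_0}^{an}$ is metrizable.
By Poineau \cite[\S3]{Poi}, the projection $\Xan\to X_{K_0}^{an}$ has a canonical continuous section.
It sends the divisorial point of a component $E$ to that of the base change of $E$.
The forms $\eta_{\pm,n}$ are defined over $K_0$, so the image of this section carries every $\mu_n$.
The image is compact, so it also carries $\mu$.
Hence the support of $\mu$ is metrizable.

Choose countably many functions in $\cD$ that separate the points of the support, and for each of them a countable dense set of good thresholds.
This gives an increasing sequence of good codings that generates the Borel $\sigma$-algebra of the support.
Part (i) follows from Proposition~\ref{prop:VWB} and Ornstein's theorems, and \S\ref{ssec:basefield} extends it to every base field.

If the Bernoulli shift is trivial, then $\mu$ takes only the values $0$ and $1$.
It is then a Dirac mass, necessarily at a fixed point.
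Any other Bernoulli shift has no atoms and has positive entropy.
Finally, $h_\mu(f)\le h_{top}(f)\le\log\lambda$ by the variational principle and \cite[Theorem 1]{FTX}.
\end{proof}

\section{Examples and the tropical picture}\label{sec:examples}

We illustrate both cases of the main theorem, and then relate it to the piecewise affine maps of \cite{Fil}.
In this section $K=\mathbb C((t))$.

\subsection{Good reduction}

Suppose that $f$ extends to an automorphism of a smooth projective model, as it does for a constant family of complex K3 surfaces.
Choose the projective embedding using this model.
Every $\mu_n$ is then supported at the divisorial point of the special fiber, so $\mu$ is the Dirac mass at that point.

\subsection{Kummer examples}\label{ssec:kummer}

Let $A$ be the square of a Tate curve, and let $f$ be given by a matrix in $\mathrm{SL}_2(\bZ)$ with spectral radius $\rho>1$.
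Then $\lambda=\rho^2$.
By the uniqueness in Proposition~\ref{prop:currents}, the currents $\eta_\pm$ are real combinations of curvatures of canonical metrics.
By Gubler's description of canonical measures \cite{Gub}, $\mu$ is Haar measure on the skeleton $\bR^2/\bZ^2$, where $f$ acts by the matrix.

Let $X$ be the Kummer K3 surface of $A$.
Again by uniqueness, the currents of $A$ and of $X$ have proportional pullbacks to the blowup of $A$ at its $2$-torsion.
So the measure of $X$ is the image of Haar measure on the sphere $(\bR^2/\bZ^2)/\pm1$, which is the tropical Kummer surface of \cite{Fil}.
Its entropy is $\log\rho=\frac12\log\lambda$.

\subsection{Maximally degenerate K3 surfaces}

For a maximally degenerate K3 surface, $f$ preserves the skeleton $\Sk(X)\subset\Xan$ and its area measure.
The simulations in \cite{Fil} show elliptic islands, on which $f$ has finite order, next to apparently chaotic regions.
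The main theorem restricts how $\mu$ can meet this picture.

\begin{corollary}[The measure and the skeleton]
Suppose that $\mu$ is not a Dirac mass.
\begin{enumerate}
\item The skeleton has $\mu$-measure $0$ or $1$, and the elliptic islands have $\mu$-measure $0$.
\item Either $\mu$ is singular with respect to area, or it is the normalized restriction of area to an invariant subset of $\Sk(X)$ of positive area.
In the second case the piecewise affine map is Bernoulli on that subset, with positive entropy.
\end{enumerate}
\end{corollary}

\begin{proof}
The measure $\mu$ is ergodic and has no atoms.
So invariant sets have measure $0$ or $1$, and the set of periodic points has measure $0$.
The absolutely continuous part of $\mu$ is invariant, so it equals $0$ or $\mu$.
In the second case its density is an invariant function, hence constant $\mu$-almost everywhere.
\end{proof}

\end{document}
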